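\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\inv}{^{-1}}
\newcommand{\tS}{\widetilde S}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\defi}{\textbf}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{example}[lem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Periodic surfaces of hyperbolic toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every hyperbolic toral automorphism whose stable and unstable spaces have dimension at least three has a power which preserves a topologically embedded closed surface of genus at least two. In particular, Smale's question on invariant submanifolds has a positive answer. When all powers of the automorphism are irreducible, these surfaces carry an arbitrarily large proportion of its entropy.
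\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}

We study the surfaces that are invariant under a hyperbolic automorphism of the torus $\T^n=\R^n/\Z^n$. Such an automorphism is a matrix $A\in GL_n(\Z)$ with no eigenvalue of modulus one. Its \defi{signature} is the pair $(p,q)$ of the dimensions of its unstable and stable spaces. A \defi{periodic surface} of $A$ is a closed connected surface, topologically embedded in $\T^n$, which is invariant under a power of $A$.

Toral automorphisms are a natural place to look for pictures of self-similar systems. Rauzy~\cite{rauzy} represented the Tribonacci substitution in the contracting plane of its matrix, and Arnoux~\cite{arnoux} mapped the Arnoux--Yoccoz surface onto the corresponding $3$-torus. Coulbois and Minervino~\cite{cm}, building on Bressaud and Jullian~\cite{bj}, draw the repelling tree of a parageometric Pisot substitution in its Rauzy fractal and read an interval exchange on its contour. These pictures are not faithful. In~\cite{cm} distinct points of the tree collide and create loops, which are removed from the finite approximations, example by example, by passing to coverings. For surfaces and Pisot matrices of size at least three, collisions cannot be avoided (Proposition~\ref{prop:pisot}). Our aim is to show that for most other matrices they can.

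This problem goes back to Smale (see \cite{hirsch,band}), who asked whether a hyperbolic toral automorphism can have a compact invariant topological submanifold other than a finite union of subtori. An invariant compact set which contains a rectifiable arc contains a translate of a subtorus~\cite{franks77,mane}. On the other hand, Hancock~\cite{hancock} and Przytycki~\cite{przytycki} built fractal invariant sets of intermediate dimensions.

The closest earlier work starts from a pseudo-Anosov homeomorphism. Using a theorem of Franks~\cite{franks70}, Fathi~\cite{fathi} mapped certain pseudo-Anosov homeomorphisms with orientable foliations into toral automorphisms, by maps which are locally injective away from the singularities. Barge and Kwapisz~\cite{bk} proved that, up to a ramified covering, such a map is almost everywhere injective. The published results on actual injectivity are negative. Band~\cite{band} showed that it fails for a class of simple foliations, and Bouwman and Kwapisz~\cite{bouwman} that it fails in genus two with orientable foliations. Boyland~\cite{boyland} records the question as open, and we know of no published example of an invariant surface of higher genus.

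We show that the existence of such surfaces follows from the signature alone.

\begin{thm}[Section~\ref{sec:proofs}]\label{thm:main}
Let $A$ be a hyperbolic automorphism of $\T^n$ of signature $(p,q)$ with $p\geq3$ and $q\geq3$. Then $A$ has an orientable periodic surface $\Sigma$ of genus at least two, on which a power of $A$ acts as a pseudo-Anosov homeomorphism. The map $\pi_1(\Sigma)\to\Z^n$ is onto, and $\Sigma$ can be chosen to contain any given finite set of periodic points.
\end{thm}

The matrix need not be irreducible or semisimple, it need not preserve a bilinear form, and $p$ may differ from $q$. Thus $n$ may be odd, although the homology of an orientable surface is symplectic. By the Franks--Manning theorem~\cite{manning}, Anosov diffeomorphisms of tori with these signatures also have periodic surfaces of higher genus.

Our surfaces are large from the dynamical point of view.

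\begin{thm}[Section~\ref{sec:proofs}]\label{thm:entropy}
Assume moreover that all powers of $A$ have irreducible characteristic polynomial. Then, for each $\varepsilon>0$, there are an integer $k\geq1$ and an $A^k$-invariant surface $\Sigma$ of genus at least two such that
\[
\htop(A^k|_\Sigma)\geq(1-\varepsilon)\,\htop(A^k).
\]
\end{thm}

\subsection{Techniques and coverings}

We build a surface homeomorphism whose action on a quotient of homology is conjugate to a power of $A$, and we prove that its Franks map is injective.

The first step is linear. A suitable power $A^N$ is conjugate over $\Q$ to a product $JUE$. The matrix $J$ is fixed. The matrix $U$ is a product of at least three commuting shears with a large coefficient $K$. The shear $E$ carries all the dependence on $N$. This is an integral version of pole placement in control theory.

We realize $U$ and $E$ by twists along two multicurves, as in the constructions of Thurston~\cite{thurston}, and $J$ by a fixed homeomorphism. Each of the shears in $U$ has its own curves, which we call a colour. If two points have the same image in the torus, they have almost the same height across each colour. Two points cannot occupy three colours, so both avoid one of them. On a covering we give different heights to all the components of the complement of this colour, and the two points are then forced into the same component.

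It remains to choose the covering so that two points which share such a component at all times stay close. We use separability in surface groups, and coverings pulled back from a dual graph in the spirit of Wise's clean complexes~\cite{wise}. We also put the multicurves in general position by partial pseudo-Anosov homeomorphisms, an idea familiar from subsurface projections~\cite{mm}. As in~\cite{cm}, coverings are the remedy for collisions, but here they remove them in the limit.

\subsection{Perspectives}

We do not treat the signatures with $\min(p,q)=2$. They leave room for only two colours, and our counting argument fails.

The power of $A$ that we need is large, and we do not know when $A$ itself has an invariant surface. Nor do we know whether irreducible automorphisms have periodic manifolds of dimension between $3$ and $n-1$.

Finally, one may look for an analogue of Theorem~\ref{thm:main} for trees. Which hyperbolic matrices have a power that is conjugate to the abelianization of a parageometric automorphism whose compact heart embeds in the contracting space?

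\section{Preliminaries and notations}

\subsection{Paths and periods}

Let $S$ be a closed oriented hyperbolic surface, $\tS$ its universal cover and $\Gamma$ the deck group. Finite coverings of $S$ are connected and are identified with finite index subgroups of $\Gamma$. Homotopies of paths fix the endpoints. The \defi{span} of a path, in $S$ or in a covering, is the distance between the endpoints of a lift to $\tS$.

A \defi{period map} is a homomorphism $\ell:H_1(S;\Z)\to\Z^n$. We represent it by a closed $\R^n$-valued $1$-form, so that every path $\gamma$ in $S$ or in a covering has a \defi{period} $\ell(\gamma)\in\R^n$, with coordinates $\ell_j(\gamma)$. We use the supremum norm, and we write $\omega(\gamma)$ for the integral of a closed form $\omega$.

A continuous function of the paths of $S$ which is additive, homotopy invariant and zero on loops is bounded, because it is the difference of the values of a continuous function at the endpoints. For instance, if a homeomorphism $\psi$ of $S$ satisfies $\ell\psi_*=J\ell$, then $\ell(\psi\gamma)-J\ell(\gamma)$ is bounded.

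\subsection{Multicurves and twists}

A \defi{multicurve} is a finite family of disjoint, pairwise non-isotopic, essential simple closed curves. We thicken them to disjoint closed annuli. Each annulus $b$ is a product of a circle and an interval, with transverse coordinate $\zeta_b\in[0,1]$.

The \defi{plateaus} are the components of the complement of the open annuli. The \defi{dual graph} is obtained by collapsing each plateau to a vertex and each annulus, through $\zeta_b$, to an edge. The \defi{lines} are the lifts to $\tS$ of the open annuli. A path in $\tS$ \defi{sees} a line if this line contains one of its endpoints or separates them. The preimage of a multicurve in a covering keeps the same name.

Fix a multicurve of $S$ whose curves are oriented and have non-zero periods, and let $X$ be a finite covering. An annulus $b$ of $X$ covers an annulus $\bar b$ of $S$ with some degree $d_b$. Let $\omega=\sum_b\omega_b\,d\zeta_b$ with $\omega_b\in d_b\Z$. The \defi{twist} with weight $\omega$ fixes the plateaus, and slides each point $z\in b$ along its circle by $\omega_b\zeta_b(z)$ turns of $\bar b$. It is a product of Dehn twists with exponents $\pm\omega_b/d_b$.

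\begin{lem}\label{lem:twist}
Let $\tau$ be such a twist. The constants below do not depend on $X$ or on $\omega$.
\begin{enumerate}
\item For every path $\gamma$, the vector
\[
\ell(\tau\gamma)-\ell(\gamma)-\sum_b\omega_b\,d\zeta_b(\gamma)\,\ell(\bar b)
\]
is bounded by a constant. It is zero if $\gamma$ is a loop.
\item For each $R_0$ there is a constant $C(R_0)$ such that, if $\gamma$ has span at most $R_0$ and a lift of $\gamma$ sees at most one line, then $\tau\gamma$ has span at most $C(R_0)(1+|\ell(\tau\gamma)|)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $z\in b$, let $\epsilon(z)$ be the period of the arc along which $z$ slides, minus $\omega_b\zeta_b(z)\ell(\bar b)$. It is bounded in terms of $\bar b$ and vanishes on $\partial b$. Extend it by zero. For a path from $z$ to $z'$ inside one annulus or one plateau, the vector in (1) equals $\epsilon(z')-\epsilon(z)$. The general case follows by additivity.

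In (2), if no line is seen then $\gamma$ is homotopic into a plateau and $\tau\gamma$ is homotopic to $\gamma$. Otherwise cut the geodesic representative of the lift at its first and last points in the closure of the line. Then $\gamma$ is homotopic to $\gamma_1\gamma_2\gamma_3$, where $\gamma_2$ lies in an annulus, and $\gamma_1,\gamma_3$ lie in plateaus and have span at most $R_0$. The twist fixes $\gamma_1$ and $\gamma_3$. The path $\tau\gamma_2$ lies in an annulus whose core has non-zero period, so its span is bounded by an affine function of the norm of its period.
\end{proof}

\subsection{Pseudo-Anosov homeomorphisms}

We refer to~\cite{fm} for the Nielsen--Thurston classification, for Thurston's construction, and for the surjectivity of the mapping class group onto the symplectic group. If $\theta$ is pseudo-Anosov and $\mu,\mu'$ are multicurves, then $\theta^k\mu$ and $\mu'$ fill the surface for large $k$. On a surface with boundary, a pseudo-Anosov homeomorphism has no periodic homotopy class of essential arcs. We need three more results.

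\begin{prop}[Franks~\cite{franks70}]\label{prop:franks}
Let $f$ be a homeomorphism of a closed surface $X$, let $M$ be a hyperbolic automorphism of a lattice $\Lambda\subset\R^n$, and let $\ell:H_1(X;\Z)\to\Lambda$ satisfy $\ell f_*=M\ell$. Then there is a continuous map $h:X\to\R^n/\Lambda$ which induces $\ell$ and satisfies $hf=Mh$.
\end{prop}

We call $h$ the \defi{Franks map}. It is obtained from any map $h_0$ inducing $\ell$ by adding the continuous solution $v:X\to\R^n$ of $Mv-v\circ f=h_0f-Mh_0$, where the right hand side is lifted to $\R^n$.

\begin{prop}[Handel~\cite{handel}]\label{prop:handel}
Let $g$ be a pseudo-Anosov homeomorphism of a closed surface, let $f$ be a homotopic homeomorphism, and let $\tilde g,\tilde f$ be lifts to the universal cover which correspond under the homotopy. Every full orbit of $\tilde g$ stays at bounded distance from some full orbit of $\tilde f$. The full $\tilde g$-orbits of two distinct points do not stay at bounded distance.
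\end{prop}

\begin{prop}[Ivanov~{\cite[Lemma~4.2]{ivanov}}]\label{prop:ivanov}
Let $\tau$ be a product of Dehn twists, with exponents $k_b$, along the curves $b$ of a multicurve. For all simple closed curves $\xi,\xi'$, the geometric intersection numbers satisfy
\[
i(\tau\xi,\xi')+i(\xi,\xi')\geq\sum_b(|k_b|-2)\,i(\xi,b)\,i(b,\xi').
\]
\end{prop}

\subsection{Separability}

\begin{prop}[Niblo~\cite{niblo}]\label{prop:niblo}
Let $H_1,H_2$ be finitely generated subgroups of $\Gamma$, and let $g\notin H_1H_2$. There is a normal subgroup $\Gamma'$ of finite index such that $g\notin H_1H_2\Gamma'$.
\end{prop}

\begin{prop}[M.~Hall, see {\cite[Theorem~6.1]{stallings}}]\label{prop:hall}
Every immersion $G'\to G$ of finite connected graphs lifts to an embedding of $G'$ in a finite covering of $G$.
\end{prop}

\section{A normal form for the powers of a hyperbolic matrix}

\subsection{Blocks}

Fix integers $u,s\geq1$, and let $m=u+s$ and $w=\min(u,s)$. We define a matrix acting on $\Z^m$, with basis $e_1,\dots,e_m$, which we call a \defi{block} of type $(u,s)$. It depends on an integer $K\geq1$ and on integers $\phi_2,\dots,\phi_m$.

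The \defi{colours} of the block are the $w$ indices
\[
u-w+1,\ u-w+3,\ \dots,\ u+w-1.
\]
For $1\leq j<m$, let $\kappa_j=K$ if $j$ is a colour and $\kappa_j=1$ otherwise. \defi{Step $j$} is the elementary matrix which adds $\kappa_jy_j$ to the coordinate $y_{j+1}$. We perform these steps in order of increasing distance from $j$ to the set of colours. Steps at equal distance are not consecutive, so they commute.

The colours come first. Let $U$ be the product of their steps, and $J$ the product of the remaining steps, which does not depend on $K$. Finally, the \defi{steering step} $E$ adds $\sum_{j=2}^m\phi_jy_j$ to $y_1$. The block is $B=JUE$.

\begin{lem}\label{lem:charpoly}
The matrix $B$ is cyclic, and its characteristic polynomial is
\[
(x-1)^m-\sum_{j=2}^m\kappa_1\cdots\kappa_{j-1}\,\phi_j\,P_j(x).
\]
The $P_j$ depend only on $(u,s)$, they form a basis of $\Z x\oplus\dots\oplus\Z x^{m-1}$, and $P_m=x^s$.
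\end{lem}

\begin{proof}
Let $\epsilon_1=1$. For $2\leq j<m$, let $\epsilon_j=1$ if step $j-1$ precedes step $j$, and $\epsilon_j=0$ otherwise. Step $j$ reads the new value of $y_j$ if $\epsilon_j=1$, and the old value if $\epsilon_j=0$. Hence, up to a unipotent left factor, $xI-B$ is the matrix with diagonal entries $x-1$, subdiagonal entries $-\kappa_jx^{\epsilon_j}$, and further entries $-\phi_2,\dots,-\phi_m$ in the first row.

For $x\neq0$ its last $m-1$ rows are independent, so $B$ is cyclic. Its determinant is as stated, with
\[
P_j=x^{\epsilon_1+\dots+\epsilon_{j-1}}(x-1)^{m-j}.
\]
The distance to the colours increases $(w-1)+(s-w)$ times as $j$ runs from $1$ to $m-1$. Thus $\sum\epsilon_j=s$ and $P_m=x^s$. The degrees occurring in $P_2$ form the interval $[1,m-1]$, and from $P_j$ to $P_{j+1}$ this interval loses one of its ends. The extreme coefficients are $\pm1$, so the $P_j$ form a basis.
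\end{proof}

We use direct sums of blocks with a common $K$, and we keep the notations $B=JUE$ for the sum. Indices such as $1$, $j$ and $m$ are always taken within a block.

\begin{prop}\label{prop:normal}
Let $A$ be hyperbolic of signature $(p,q)$ with $p,q\geq3$. There are a list of types of blocks, with at least three colours in all, and an infinite set $\mathcal N$ of positive integers, with the following property. For all positive integers $K,Q$ and all large $N\in\mathcal N$, one can choose the $\phi_j$ in $Q\Z$ so that $B$ is conjugate to $A^N$ over $\Q$. In each block, as $N\to\infty$,
\[
|\phi_m|\to\infty\quad\text{and}\quad\phi_j/\phi_m\to0\ \text{ for }j<m.
\]
If all powers of $A$ are irreducible, there is a single block and $\log|\phi_m|\sim N\htop(A)$.
\end{prop}

\begin{proof}
Let $\chi_1,\chi_2,\dots$ be the invariant factors of $A^N$, where $\chi_{i+1}$ divides $\chi_i$. They are monic integer polynomials with constant term $\pm1$. Hence $\chi_i$ has $u_i\geq1$ roots outside the unit circle and $s_i\geq1$ roots inside. Let $\mathcal N$ be an infinite set of factorials on which the list of the $(u_i,s_i)$ is constant.

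The number of colours is $\sum_i\min(u_i,s_i)$. It is clearly at least three if there is one factor, or if there are three or more. If there are two, then $u_1\geq u_2$ and $u_1+u_2\geq3$, so $u_1\geq2$. Likewise $s_1\geq2$, and the sum is again at least three.

Let $\chi$ be an invariant factor, of type $(u,s)$, and let $L=3QK^n$. For large $N\in\mathcal N$ we have $A^N\equiv I$ modulo $L$. The roots of $\chi$ are then congruent to $1$ modulo $L$ as algebraic integers, so $\chi\equiv(x-1)^m$ modulo $L$. In particular these two polynomials have the same constant term. By Lemma~\ref{lem:charpoly},
\[
(x-1)^m-\chi=\sum_{j=2}^mb_jP_j\quad\text{with }b_j\in L\Z.
\]
Put $\phi_j=b_j/(\kappa_1\cdots\kappa_{j-1})\in Q\Z$. The block is cyclic with characteristic polynomial $\chi$, which gives the conjugacy.

Let $V$ be the product of the moduli of the roots of $\chi$ outside the unit circle. It grows exponentially with $N$. The coefficient of $x^s$ in $\chi$ has modulus equivalent to $V$, and the other coefficients are $o(V)$. Since $P_m=x^s$, the numbers $b_2,\dots,b_{m-1}$ depend only on these other coefficients. Thus $|b_m|\sim V$ and $b_j=o(V)$ for $j<m$. With a single block, $\log V=N\htop(A)$.
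\end{proof}

\subsection{Bounded pseudo-orbits}

On a surface the linear maps will act only up to errors, and some of these errors are multiplied by $K$ or by the $\phi_j$. The next bound is nevertheless independent of these parameters.

\begin{lem}\label{lem:bounded}
Assume that in each block
\begin{equation}\label{eq:dominant}
2+\sum_{j<m}|\phi_j|\leq2^{-n-1}|\phi_m|.
\end{equation}
Let $(y_t),(y'_t),(y''_t)$ be bounded sequences in $\R^n$, indexed by $t\in\Z$. Suppose that, up to errors of norm at most $C_0$,
\[
y'_t=y_t+\sum_{\text{blocks}}\Big(\sum_j\phi_jv_{t,j}\Big)e_1,\qquad
y''_t=y'_t+K\sum_{\text{colours }j}v'_{t,j}\,e_{j+1},\qquad
y_{t+1}=Jy''_t,
\]
where $|v_{t,j}-y_{t,j}|\leq C_0$ and $|v'_{t,j}-y'_{t,j}|\leq C_0$. Then all the terms have norm at most $C_1=2^{n+3}C_0$, and
\[
|v'_{t,j}|\leq(2C_1+C_0)/K\quad\text{for every colour }j.
\]
\end{lem}

\begin{proof}
Insert intermediate vectors by applying the steps of $J$ one at a time. Work in one block. Let $Y_j$ be the supremum of the modulus of the $j$-th coordinate over all these vectors, and let $Y=\max Y_j$.

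When step $j$ is performed, its effect on the coordinate $j+1$ shows that the coordinate $j$ has modulus at most $2Y_{j+1}+2C_0$. When the steering step is performed, its effect on the first coordinate and \eqref{eq:dominant} show that the coordinate $m$ has modulus at most $2^{-n-1}Y+2C_0$.

Apart from the errors, each coordinate is modified by only one of the steps. Between two occurrences of that step it varies by at most $3C_0$, and one of the two bounds above applies to it at some moment. Therefore
\[
Y_j\leq2Y_{j+1}+5C_0\quad(j<m),\qquad Y_m\leq2^{-n-1}Y+5C_0.
\]
This gives $Y\leq Y/4+5\cdot2^mC_0$, hence $Y\leq C_1$. The last assertion is read from the equation for $y''_t$.
\end{proof}

\section{Curves and coverings}

From now on $A$ is as in Theorem~\ref{thm:main}, and the list of blocks is fixed by Proposition~\ref{prop:normal}. Nothing in this section depends on $K$ or $N$.

\subsection{The base surface}

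Let $S$ have genus $n+2$. Take a symplectic basis $(\alpha_i,\beta_i)$ of $H_1(S;\Z)$, and index $n$ of its pairs by the coordinates of $\Z^n$. Define $\ell(\alpha_j)=e_j$ for these indices, and $\ell=0$ on the other basis vectors. On loops, $\ell_j$ is then the algebraic intersection number with $\beta_j$.

A basis of an isotropic direct summand of $H_1(S;\Z)$ extends to a symplectic basis. It is therefore represented by a multicurve with a single plateau. We choose two such multicurves.

The \defi{steering multicurve} $c$ has, for each block, one curve in each of the classes
\[
\alpha_1,\ \alpha_1+\beta_2,\ \dots,\ \alpha_1+\beta_m.
\]
These curves have period $e_1$. For $2\leq j\leq m$, let $\omega_j$ be the difference of the transverse forms $d\zeta_b$ of the curves $\alpha_1+\beta_j$ and $\alpha_1$. We orient the transverse coordinates so that $\omega_j$ agrees with $\ell_j$ on loops.

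The \defi{test multicurve} $a$ has, for each colour $j$, two curves \defi{of colour $j$}, in the classes $\alpha_{j+1}$ and $\alpha_{j+1}+\beta_j$. These classes span an isotropic summand because no two colours are consecutive. The curves of colour $j$ have period $e_{j+1}$. The difference $\omega'_j$ of their transverse forms agrees with $\ell_j$ on loops.

We also need an orientation preserving homeomorphism $\psi$ of $S$ with $\ell\psi_*=J\ell$. It exists because $J\oplus{}^tJ\inv\oplus I$ is symplectic. We fix a lift of $\psi$ to $\tS$, and we denote by $\psi$ this lift and the maps it induces on coverings.

\subsection{Pieces and cells}

A \defi{future piece} of $S$ is the complement of the open annuli of one colour. A \defi{past piece} is the image under $\psi$ of a future piece. In a covering, the pieces are the components of their preimages.

We shall arrange that each colour of $a$, and its image under $\psi$, fills $S$ together with $c$ and is in minimal position with $c$. The annuli of $c$ then cut each piece $P$ into discs. Those in the plateaus of $c$ are the \defi{faces} of $P$, and those in the annuli of $c$ are its \defi{bands}. Thus $P$ is a thickened graph $G_P$, with the faces as vertices and the bands as edges, and $G_P$ maps to the dual graph of $c$. In $\tS$, distinct bands attached to a face lie in distinct lines of $c$, since there are no bigons. We say that these lines \defi{bound} the face.

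A past or future \defi{cell} is the union, in $\tS$, of a band of a past or future piece and its two faces. A path is \defi{short} if it lifts into a cell.

\begin{lem}\label{lem:general}
One can choose $a$ and $\psi$ so that the filling condition above holds and:
\begin{enumerate}
\item[(G1)] two distinct lines of $c$ never bound both a common past face and a common future face;
\item[(G2)] two distinct lines of $a$ never meet both a common future cell and the preimage under $\psi$ of a common past cell.
\end{enumerate}
\end{lem}

\begin{proof}
The plateaus of $c$ and of $a$ have genus at least two. In each of them, and in $S$, we can find two curves which fill it and each of which bounds a one-holed torus. Thurston's construction gives homeomorphisms $\theta_c,\theta_a,\theta$ acting trivially on $H_1(S;\Z)$. The first two are supported in the plateaus of $c$ and $a$ and are pseudo-Anosov there. The third is pseudo-Anosov on $S$.

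Replace $a$ by its image under a large power of $\theta$, so that each colour fills with $c$, and put it in minimal position. In the same way, choose $\psi_0$ with $\ell\psi_{0*}=J\ell$ such that the filling condition holds for $\psi_0(a)$. Put
\[
\psi=\theta_c^k\,\psi_0\,\theta_a^k.
\]
The map $\theta_a$ preserves the future pieces, and $\theta_c$ fixes the annuli of $c$. So the filling condition holds for $\psi$. Moreover the past faces and cells of $\psi$ are the images under $\theta_c^k$ of those of $\psi_0$. The preimages under $\psi$ of its past cells are the images under $\theta_a^{-k}$ of the corresponding sets for $\psi_0$.

Each of (G1) and (G2) asks that two finite sets of $\Gamma$-orbits of pairs of distinct lines be disjoint. One set is fixed, and the other is the image of a fixed set under $\theta_c^k$ or $\theta_a^{-k}$. An ordered pair of distinct lines determines a homotopy class of essential arcs in the plateau, namely the first passage through a plateau on the way from one line to the other. Hence no orbit of pairs is periodic, and both conditions hold for large $k$.
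\end{proof}

\subsection{A first covering}\label{sec:first}

We now fix constants, which depend only on the data on $S$.

Let $C_0$ exceed the constants of Lemma~\ref{lem:twist}(1) for $c$ and $a$, the bound on $|\ell(\psi\gamma)-J\ell(\gamma)|$, and the bounds on $1+|\omega_j(\gamma)-\ell_j(\gamma)|$ and $1+|\omega'_j(\gamma)-\ell_j(\gamma)|$. Let $C_1$ be given by Lemma~\ref{lem:bounded}. Let $R_0$ bound the diameters of the cells and of their preimages under $\psi$. With $C(R_0)$ valid for both $c$ and $a$, put
\[
R=R_0+C(R_0)(1+C_1).
\]
Finally, let $D\geq2$ be an integer larger than $C_1+|\ell(\eta)|$ for all paths $\eta$ of span at most $R_0$.

A \defi{marker} is a point of $\tS$, a line of $c$ or a line of $a$.

\begin{lem}\label{lem:first}
There is a characteristic subgroup $\Gamma_0$ of finite index in $\Gamma$ such that $\ell(\Gamma_0)\subseteq D\Z^n$ and the following holds. Let $(Z_1,Z_2)$ and $(Z'_1,Z'_2)$ be two pairs of markers, the two markers of each pair being at distance at most $R$. If $Z'_i\in\Gamma_0Z_i$ for $i=1,2$, then some element of $\Gamma$ maps the first pair to the second.
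\end{lem}

\begin{proof}
The required properties pass to subgroups, so it is enough to find a normal subgroup with the second one. We may assume that $Z'_1=Z_1$ and $Z'_2=gZ_2$ with $g\in\Gamma_0$. The stabilizers $H_1,H_2$ of $Z_1,Z_2$ are trivial or cyclic, and they act cocompactly on the closures of the markers. After translating the whole configuration, $H_1$ and $H_2$ therefore belong to a finite list, and $g\in H_1FH_2$ for a finite set $F$. The list and $F$ depend only on $R$.

By Proposition~\ref{prop:niblo}, choose $\Gamma_0$ so that, for all $H_1,H_2$ in the list, every element of $F\cap H_1H_2\Gamma_0$ lies in $H_1H_2$. As $\Gamma_0$ is normal and $g\in\Gamma_0\cap H_1FH_2$, we get $g=h_1h_2$ with $h_i\in H_i$. Then $h_1$ maps $(Z_1,Z_2)$ to $(Z_1,gZ_2)$.
\end{proof}

Let $S_0=\tS/\Gamma_0$. We record three consequences, valid in $S_0$ and in all its coverings.
\begin{enumerate}
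\item[(S1)] Two paths with the same endpoints, whose spans add up to at most $R$, are homotopic.
\item[(S2)] Distinct sides of a face along which bands are attached lie on distinct annuli of $c$.
\item[(S3)] Two distinct annuli of $c$ never bound both a common past face and a common future face.
\end{enumerate}
For (S1) and (S2), compare a pair of points or of lines $(Z,Z')$ with the pair $(Z,Z)$. For (S3), use (G1).

\subsection{Tight coverings}

\begin{defn}
A finite covering $X$ of $S_0$ is \defi{tight} if the graph of each piece of $X$ embeds in the dual graph of $c$, and if the graphs of a past piece and of a future piece meet in the empty set, in one vertex, or in one closed edge.
\end{defn}

\begin{lem}\label{lem:tight}
Every finite covering $X$ of $S_0$ has a tight finite covering.
\end{lem}

\begin{proof}
Let $G$ be the dual graph of $c$ in $X$. A finite covering $G'$ of $G$ pulls back to a covering of $X$ with dual graph $G'$. The graphs of its pieces are the components of the fibre products $G_P\times_GG'$. So we can work with graphs.

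By (S2), the maps $G_P\to G$ are immersions. Apply Proposition~\ref{prop:hall} to each of them, and take a regular covering $G'$ which covers all the resulting graphs. For each $P$, one component of the fibre product embeds in $G'$, and by regularity all of them do. By (S3), the graphs of a past piece and of a future piece in $G'$ do not share two edges at a vertex. By (S2), they have no loop edge. Their intersection is thus a disjoint union of vertices and closed edges.

Let $G''\to G'$ be the covering with group $H_1(G';\Z/2)$. The graphs of the pieces still embed. Suppose that two vertices of $G''$ lie in both a past graph and a future graph, and join them by an edge path in each. The two projections to $G'$ define the same chain modulo $2$. This chain is supported in the intersection described above, and its boundary consists of the two endpoints. So it is zero or a single edge. In the first case the two vertices are equal. In the second they are joined by a lift of that edge, which lies in both graphs. Hence the intersection in $G''$ is connected. It shares the local description of the intersection in $G'$, so it is empty, a vertex or a closed edge.
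\end{proof}

Here is how tightness will be used.

\begin{lem}\label{lem:short}
Let $X$ be tight. Let $z_1,z_2$ lie in a past piece and $z'_1,z'_2$ in a future piece. Assume that $z_i$ and $z'_i$ have the same image in the dual graph of $c$, for $i=1,2$. Then $z_1,z_2$ are joined by a past short path, and $z'_1,z'_2$ by a future short path.
\end{lem}

\begin{proof}
The two images lie in one vertex or one closed edge common to the two graphs. As these graphs embed, the part of each piece over it is a face, or a band with its two faces.
\end{proof}

A tight covering need not be invariant under $\psi$, and a covering of a tight covering need not be tight. So we apply Lemma~\ref{lem:tight} twice. Choose finite index subgroups
\[
\Gamma_0\supseteq\Gamma_1\supseteq\Gamma_2\supseteq\Gamma_3
\]
such that $\Gamma_1$ and $\Gamma_3$ define tight coverings and $\Gamma_2$ is characteristic in $\Gamma$. Let
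\[
S_1=\tS/\Gamma_1,\qquad X_t=\tS/\psi^t\Gamma_3\psi^{-t}\quad(t\in\Z).
\]
The sequence $(X_t)$ has some period $r\geq1$. Every $X_t$ covers $S_1$, and $X_t$ is tight when $r$ divides $t$. The map $\psi$ induces homeomorphisms $X_t\to X_{t+1}$, which cover a homeomorphism of $S_0$.

\section{The invariant surface}

\subsection{The homeomorphism}

We lift the forms $\omega_j$ and $\omega'_j$ to $X_t$ and perturb them by exact forms. All choices are made $r$-periodically in $t$.

For each colour $j$, choose a continuous function $\rho$ on $X_t$ which is constant on the components of the complement of the open annuli of colour $j$, and affine in $\zeta_b$ on these annuli. We require its values on the components to be pairwise distinct rational numbers in $[0,1/4]$. Put $\hat\omega'_j=\omega'_j+d\rho$. All annuli of colour $j$ have a non-zero coefficient in $\hat\omega'_j$. The form $\omega'_j$ has integer integrals between these components. Hence there is $\delta>0$ such that
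\begin{equation}\label{eq:gap}
|\hat\omega'_j(\gamma)|\geq\delta\quad\text{if $\gamma$ joins two distinct future pieces of colour $j$.}
\end{equation}

For each block, choose a function $\rho$ in the same way, using the annuli of $c$ which belong to this block. Put $\hat\omega_m=\omega_m+d\rho$, and $\hat\omega_j=\omega_j$ for $j<m$. The two sides of one of these annuli lie in different components. Otherwise some $\omega_j$ would take the value $\pm1$ on a loop, whereas all periods of loops lie in $D\Z^n$. So all annuli of the block have a non-zero coefficient in $\hat\omega_m$.

Choose an integer $Q\geq1$ such that, for all these forms, $Q$ times the coefficient of each annulus $b$ lies in $d_b\Z$. Let $K$ be a multiple of $Q$, let $N\in\mathcal N$ be large, and let the $\phi_j\in Q\Z$ be given by Proposition~\ref{prop:normal}. Let $\tau_c$ and $\tau_a$ be the twists of $X_t$ along $c$ and $a$ with respective weights
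\[
\sum_{\text{blocks}}\ \sum_{j=2}^m\phi_j\,\hat\omega_j\qquad\text{and}\qquad K\sum_{\text{colours }j}\hat\omega'_j.
\]
Define
\[
f_t=\psi\,\tau_a\,\tau_c:X_t\to X_{t+1},\qquad f=f_{r-1}\cdots f_1f_0:X_0\to X_0.
\]
By Lemma~\ref{lem:twist}(1), the maps $\tau_c$, $\tau_a$ and $\psi$ act on the periods of loops by $E$, $U$ and $J$. Thus $\ell f_*=B^r\ell$.

The order of the choices matters. The coverings, the forms, $\delta$ and $Q$ are fixed first. Then $K$ is taken large, in particular so that
\begin{equation}\label{eq:K}
K\delta>2C_1+C_0.
\end{equation}
Finally $N$ is taken large in terms of $K$, in particular so that \eqref{eq:dominant} holds.

\begin{prop}\label{prop:pA}
For $K$ and then $N$ large, $f$ is isotopic to a pseudo-Anosov homeomorphism. If there is a single block, its stretch factor is at least $(|\phi_m|/4Q)^r$.
\end{prop}

\begin{proof}
The exponents of the Dehn twists in $\tau_a$ have modulus at least $K/Q$. For large $N$, those in $\tau_c$ have modulus at least $|\phi_m|/2Q$, where $\phi_m$ belongs to the relevant block.

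Consider the bi-infinite sequence of twists. Let $\mu$ be the multicurve of one of them, and let $\mu^-,\mu^+$ be those of the previous and next twists, seen on the same surface. The triple $(\mu^-,\mu,\mu^+)$ is $(\psi a,c,a)$ or $(c,a,\psi\inv c)$. Since $\mu^-$ and $\mu$ fill, there is a constant $C_2$, independent of $K$ and $N$, such that every simple closed curve $\xi$ satisfies
\[
i(\xi,\mu^+)\leq C_2\big(i(\xi,\mu^-)+i(\xi,\mu)\big).
\]

Follow an essential simple closed curve under the successive maps. Let $I_k$ be its intersection number with the multicurve of the $k$-th twist, at the time of this twist. Let $\nu_k$ be the least modulus of the exponents of this twist. Every curve of $\mu$ meets $\mu^+$, so Proposition~\ref{prop:ivanov} gives
\[
I_{k+1}\geq(\nu_k-2-C_2)I_k-C_2I_{k-1}.
\]
Take $K$ and $N$ so large that $\nu_k\geq2C_2+4$ for all $k$. Then
\begin{equation}\label{eq:growth}
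I_k\geq I_{k-1}\ \Longrightarrow\ I_{k+1}\geq(\nu_k-2-2C_2)I_k\geq2I_k.
\end{equation}

If the isotopy class of the curve were periodic under $f$, then \eqref{eq:growth}, at an index where $I_k$ is maximal, would force all the $I_k$ to vanish. This is impossible because consecutive multicurves fill. So the class of $f$ is pseudo-Anosov.

Now start from a curve of $\psi a$, so that $I_{-1}=0<I_0$. Then \eqref{eq:growth} applies at every index $k\geq0$. With a single block and $N$ large, each $f_t$ multiplies the intersection number by at least $|\phi_m|/4Q$. The stretch factor is the exponential growth rate of these numbers.
\end{proof}

\subsection{From bounded periods to bounded spans}

The next proposition is the heart of the proof.

\begin{prop}\label{prop:shadow}
Let $\gamma$ be a path in $X_0$ such that the periods $\ell(f^k\gamma)$, $k\in\Z$, are bounded. Then there is a path $\eta$ with the same endpoints as $\gamma$ such that every $f^k\eta$, $k\in\Z$, has span at most $R_0$.
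\end{prop}

\begin{proof}
Define paths in $X_t$, for all $t\in\Z$, by
\[
\gamma_0=\gamma,\qquad\gamma'_t=\tau_c\gamma_t,\qquad\gamma''_t=\tau_a\gamma'_t,\qquad\gamma_{t+1}=\psi\gamma''_t.
\]

\emph{The endpoints share a piece.} By Lemma~\ref{lem:twist}(1) and the choice of $C_0$, the periods of these paths are bounded and satisfy the hypotheses of Lemma~\ref{lem:bounded}, with $v_{t,j}=\hat\omega_j(\gamma_t)$ and $v'_{t,j}=\hat\omega'_j(\gamma'_t)$. So all these periods have norm at most $C_1$, and by \eqref{eq:K},
\[
|\hat\omega'_j(\gamma'_t)|<\delta\quad\text{for every colour }j.
\]
There are at least three colours. Hence there is a colour whose open annuli contain neither endpoint of $\gamma'_t$. By \eqref{eq:gap}, both endpoints lie in the same future piece of this colour. The twist $\tau_a$ preserves this piece, so both endpoints of $\gamma_{t+1}$ lie in the same past piece.

\emph{The endpoints are joined by short paths.} The twist $\tau_c$ does not change the image of a point in the dual graph of $c$. We can therefore apply Lemma~\ref{lem:short} to the endpoints of $\gamma_t$ and $\gamma'_t$. We do so in $X_t$ when $r$ divides $t$, and after projecting to $S_1$ otherwise. Projecting to $S_0$, we get a past short path $\eta_t$ and a future short path $\eta'_t$. Put $\eta''_t=\psi\inv\eta_{t+1}$.

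The paths $\eta_t,\eta'_t,\eta''_t$ have span at most $R_0$, and have the same endpoints as the projections to $S_0$ of $\gamma_t,\gamma'_t,\gamma''_t$. They also have the same periods as these paths. Indeed, each difference is the period of a loop of $S_0$, so it lies in $D\Z^n$, and its norm is less than $D$.

Say that $\eta_t$ \emph{fits} if it lifts to a path of $X_t$ with the same endpoints as $\gamma_t$, and similarly for $\eta'_t$ and $\eta''_t$. We then give the same name to this lift. By construction $\eta_t$ fits when $r$ divides $t$. We show that if $\eta_t$ fits, then $\eta_{t+1}$ fits and is homotopic to $f_t\eta_t$.

\emph{The steering twist.} The loop formed by $\gamma_t$ and $\eta_t$ has period zero, and so does its image under $\tau_c$. Hence $\ell(\tau_c\eta_t)=\ell(\gamma'_t)$ has norm at most $C_1$. A short path sees at most one line of $c$. By Lemma~\ref{lem:twist}(2), the span of $\tau_c\eta_t$ is at most $R-R_0$. By (S1), its projection to $S_0$ is homotopic to $\eta'_t$. So $\eta'_t$ fits and is homotopic to $\tau_c\eta_t$.

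\emph{The test twist.} Take a lift of $\eta'_t$ to $\tS$. To each endpoint associate a marker: the line of $a$ which contains it if there is one, and the endpoint itself otherwise. Do the same for a lift of $\eta''_t$. The twist $\tau_a$ preserves each annulus and fixes the plateaus, so corresponding markers have the same image in $S_0$. By Lemma~\ref{lem:first}, after translating the second lift by an element of $\Gamma$, the two lifts have the same markers.

Every line of $a$ seen by the first lift is then met by both lifts. The first lies in a future cell, and the second in the preimage under $\psi$ of a past cell. By (G2), the first lift sees at most one line of $a$.

We now argue as for the steering twist. The period $\ell(\tau_a\eta'_t)=\ell(\gamma''_t)$ has norm at most $C_1$, so the span of $\tau_a\eta'_t$ is at most $R-R_0$. By (S1), $\eta''_t$ fits and is homotopic to $\tau_a\eta'_t$. Applying $\psi$, we see that $\eta_{t+1}$ fits and is homotopic to $f_t\eta_t$.

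By induction from each multiple of $r$, this holds for all $t\in\Z$. Take $\eta=\eta_0$. Then $f^k\eta$ is homotopic to $\eta_{kr}$ for all $k\in\Z$.
\end{proof}

\subsection{Proofs of the theorems}\label{sec:proofs}

Let $g$ be the pseudo-Anosov homeomorphism of $X_0$ isotopic to $f$. The group $\Lambda=\ell(H_1(X_0;\Z))$ has finite index in $\Z^n$. It is invariant under $B^r$, which is hyperbolic since $B$ is conjugate to $A^N$. Let $h:X_0\to\R^n/\Lambda$ be the Franks map of $g$.

\begin{prop}\label{prop:embedding}
The map $h$ is a topological embedding.
\end{prop}

\begin{proof}
As $X_0$ is compact, it is enough to prove that $h$ is injective. Assume that $h(x_1)=h(x_2)$. Since $h$ induces a surjection onto $\Lambda$, some path from $x_1$ to $x_2$ is mapped by $h$ to a null-homotopic loop. The same is then true of all its images under powers of $g$. The displacement of a path under $h$ differs from its period by a bounded amount, so these images have bounded periods.

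Lift the path to $\tS$, with endpoints $\tilde x_1,\tilde x_2$. By Proposition~\ref{prop:handel}, there are points $\tilde y_1,\tilde y_2$ whose $\tilde f$-orbits stay at bounded distance from the $\tilde g$-orbits of $\tilde x_1,\tilde x_2$. A path from $\tilde y_1$ to $\tilde y_2$ projects to a path which satisfies the hypothesis of Proposition~\ref{prop:shadow}. Hence there is $\sigma\in\Gamma_3$ such that the $\tilde f$-orbits of $\tilde y_1$ and $\sigma\tilde y_2$ stay at bounded distance.

The lifts $\tilde f$ and $\tilde g$ induce the same automorphism of $\Gamma_3$. So the $\tilde g$-orbits of $\tilde x_1$ and $\sigma\tilde x_2$ also stay at bounded distance. By Proposition~\ref{prop:handel}, $\tilde x_1=\sigma\tilde x_2$, that is, $x_1=x_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $P$ be an invertible rational matrix with $PA^N=BP$, scaled so that $P\Z^n\subseteq\Lambda$. It induces a finite covering $\T^n\to\R^n/\Lambda$, which semiconjugates $A^{Nr}$ to $B^r$. Let $\Sigma$ be the preimage of $h(X_0)$. By Proposition~\ref{prop:embedding} it is a finite covering of $X_0$. Since $h$ is onto on fundamental groups, $\Sigma$ is connected and $\pi_1(\Sigma)\to\Z^n$ is onto. Thus $\Sigma$ is a closed orientable surface of genus at least two. It is invariant under $A^{Nr}$, which acts on it as a lift of $g$.

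The surface $\Sigma$ contains a periodic point. After translating by its opposite and taking a further power, we may assume that $0\in\Sigma$. Periodic points of $A$ are torsion points. For a suitable integer $k$, the preimage of $\Sigma$ under multiplication by $k$ therefore contains any given finite set of them. This preimage has the other properties for the same reasons as above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
There is a single block. The entropy of $A^{Nr}$ on $\Sigma$ is the logarithm of the stretch factor of $g$. By Proposition~\ref{prop:pA} it is at least $r\log(|\phi_m|/4Q)$. The integers $r$, $Q$ and $K$ do not depend on $N$, and $\log|\phi_m|\sim N\htop(A)$ by Proposition~\ref{prop:normal}. It remains to take $N$ large.
\end{proof}

\section{Examples}

\subsection{Pisot matrices}

Some hypothesis on the signature is necessary. The following observation is classical, and we include its short proof.

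\begin{prop}\label{prop:pisot}
If $\min(p,q)=1$ and $n\geq3$, then $A$ has no periodic surface.
\end{prop}

\begin{proof}
Replacing $A$ by its inverse and by a power, assume that $p=1$ and that a surface $\Sigma$ is invariant. The restriction of $A$ to $\Sigma$ is expansive. By Hiraide~\cite{hiraide} and Lewowicz~\cite{lewowicz}, it is conjugate to an Anosov or a pseudo-Anosov homeomorphism. So $\Sigma$ contains an arc whose backward images shrink to points. This arc is a segment parallel to the unstable line of $A$.

The closure of the unstable line is an invariant subtorus. On the quotient torus, $A$ is an automorphism with only contracting eigenvalues, so this quotient is trivial. The forward images of the segment are therefore dense, and $\Sigma=\T^n$. This is impossible.
\end{proof}

This applies to the matrix $M_\sigma$ of the Tribonacci substitution, and to every irreducible unimodular Pisot matrix of size at least three.

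\subsection{Three normal forms}

\begin{example}
Let $A=M_\sigma\oplus M_\sigma\inv$. Its characteristic polynomial
\[
(x^3-x^2-x-1)(x^3+x^2+x-1)
\]
is that of the contour substitution of Tribonacci in~\cite{cm}. Neither factor has a periodic surface, but $A$ has signature $(3,3)$, so it has one.

There is a single block, with colours $1,3,5$, and $J$ is the product of steps $2$ and $4$. The characteristic polynomial of $B$ is
\begin{multline*}
(x-1)^6-K\phi_2\,x(x-1)^4-K\phi_3\,x^2(x-1)^3\\
-K^2\phi_4\,x^2(x-1)^2-K^2\phi_5\,x^3(x-1)-K^3\phi_6\,x^3.
\end{multline*}
Here $\phi_3=\phi_5=0$. The numbers $K\phi_2$, $-K^2\phi_4$ and $K^3\phi_6$ are the elementary symmetric functions of the three numbers $\lambda^N+\lambda^{-N}-2$, where $\lambda$ runs over the eigenvalues of $M_\sigma$.
\end{example}

\begin{example}
Let $A$ be the product of three copies of the same hyperbolic matrix $A_0\in SL_2(\Z)$. There are three blocks of type $(1,1)$, each with one colour. We have $J=I$ and $K\phi_2=\operatorname{tr}(A_0^N)-2$ in each block.
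\end{example}

\begin{example}
By Rouch\'e's theorem, the polynomial $x^7-3x^3-1$ has three roots inside the unit circle and four outside. Its companion matrix has signature $(4,3)$, and thus has a periodic surface in $\T^7$. In the block of type $(4,3)$ the colours are $2,4,6$, and $J$ is the product of steps $1$, $3$ and $5$.
\end{example}

\end{document}
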